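\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Least gradient problem in three dimensions]{Least gradient problem in three dimensions with respect to a strictly convex norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study level surfaces in the least gradient problem in $\R^3$ for a norm $\phi$ with strictly convex unit ball. Neither smoothness nor ellipticity of $\phi$ is assumed. We prove that every level surface is $C^1$ outside a closed set of Hausdorff dimension less than one, that almost every level surface of a Lipschitz solution has no singular points, and that for an open and dense set of such norms there are no singularities at all. Strict convexity is necessary for each of these conclusions.
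\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the anisotropic least gradient problem
\begin{equation}\label{problem}\tag{ALGP}
\min\Big\{\int_\Omega\phi(Du):\quad u\in BV(\Omega),\quad u|_{\partial\Omega}=f\Big\},
\end{equation}
where $\Omega\subset\R^3$ and $\phi$ is a norm, not necessarily differentiable. The superlevel sets of a solution are $\phi$-minimal, i.e. they minimize the $\phi$-perimeter. We ask how regular their boundaries are.

In the plane the answer was given by G\'orny \cite{Gor}; see also \cite{Goe}. If the unit ball $B_\phi(0,1)$ is strictly convex, then $\phi$-minimal boundaries consist of line segments, however rough or degenerate $\phi$ may be. G\'orny derives uniqueness, continuity and the structure of solutions from this fact. In space, the classical answer is the theorem of Schoen, Simon and Almgren \cite{SSA}: the boundaries are smooth if $\phi$ is smooth and uniformly elliptic. Here we drop both hypotheses and suppose only that $B_\phi(0,1)$ is strictly convex. We obtain three results.

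(1) The boundary of a $\phi$-minimal set in $\R^3$ is a $C^1$ surface wherever it is close to a plane. Its singular set is closed and has Hausdorff dimension at most $\alpha$, where $\alpha=\alpha(\phi)<1$ (Theorems \ref{thm:flat} and \ref{thm:size}).

(2) If $u$ is a locally Lipschitz function of $\phi$-least gradient, then almost every level set of $u$ is a $C^1$ surface without singular points (Theorem \ref{thm:ae}).

(3) The strictly convex norms for which all minimal sets have $C^1$ boundary form an open and dense set in the uniform topology. This set contains every strictly convex norm of class $C^{1,1}$. For each norm in it, entire minimal sets are half-spaces (Theorem \ref{thm:open}).

Each of these conclusions fails whenever $B_\phi(0,1)$ is not strictly convex. We do not decide whether singular points actually occur for some strictly convex norm.

The existing regularity theory for $\phi$-minimal sets rests on linearization and needs two-sided bounds on $D^2\phi$. It is the basis of the results of Jerrard, Moradifam and Nachman \cite{JMN}. Its most general form known to us, due to Figalli \cite{Fig}, covers uniformly convex integrands of class $C^{1,1}$. For general norms see \cite{ANP}, and for cylindrical ones \cite{BNK}. To our knowledge, for a general strictly convex norm on $\R^3$ it was not known that a minimal boundary has even one point near which it is $C^1$.

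More is known for surfaces which are assumed to be Lipschitz graphs. De Silva and Savin \cite{DSS} and Lacombe and Lamy \cite{LL} proved $C^1$ regularity when ellipticity degenerates at finitely many slopes. Lamy and Tione \cite{LT} allowed degeneracy on certain curves. For all continuous strictly monotone equations they also proved a flatness theorem, and differentiability outside an $\Hh^1$-null set which is not shown to be closed. We use the determinant estimate of \cite{DSS}, and the idea from \cite{LT} that the curvature of a blow-up concentrates at the origin, so that the blow-up should be ruled. Our surfaces need not be graphs, we have no bound on their topology, and ellipticity may fail at every direction.

In Section 2 we collect the facts on $\phi$-minimal sets and prove a comparison principle. In Section 3 we show that smooth minimal surfaces for norms tending to $\phi$ converge in $C^1$ as soon as their total anisotropic curvature is bounded. Section 4 contains the proofs of (1)--(3). Section 5 treats unit balls which are not strictly convex, and in Section 6 we discuss what remains open.

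\section{Preliminaries}

We call a norm \emph{strictly convex} if its unit ball is. In Sections 2--4, $\phi$ is a fixed strictly convex norm on $\R^3$. Norms converge if they converge uniformly on the unit sphere, and the constants $c,C$ are uniform for norms near $\phi$. We write $x=(x',x_3)$, and $B'_r$ for discs in $\R^2$. Strict convexity will often be used in the following form: if $\mu$ is a finite positive measure and $|\nu|=1$, then
\begin{equation}\label{eq:jensen}
\phi\Big(\int\nu\,d\mu\Big)=\int\phi(\nu)\,d\mu\quad\Longrightarrow\quad\nu\text{ is constant }\mu\text{-a.e.}
\end{equation}

\subsection{$\phi$-minimal sets}

For a norm $\psi$ and a set $E$ of locally finite perimeter with outer normal $\nu$, let
$$P_\psi(E,\zeta)=\int_{\partial^*E}\zeta\,\psi(\nu)\,d\Hh^2,\qquad P_\psi(E,A)=P_\psi(E,\chi_A).$$

\begin{dfn}
A set $E$ is \emph{$\psi$-minimal} in an open set $V$ if $P_\psi(E,A)\le P_\psi(G,A)$ whenever $E\Delta G\Subset A\Subset V$ and $A$ is open. It is \emph{entire} if $V=\R^3$ and its perimeter is not zero. A function $u\in BV_{loc}(V)$ is \emph{of $\psi$-least gradient} if it minimizes $\int\psi(Du)$ under compactly supported perturbations.
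\end{dfn}

The following facts are standard and use only convexity of the norm; see \cite{ANP,DPM,Maz}.

(P1) A minimal set has an open representative, which we always use, such that
$$|E\cap B_r(x)|\ge cr^3,\qquad |B_r(x)\setminus E|\ge cr^3,\qquad cr^2\le\Hh^2(\partial E\cap B_r(x))\le Cr^2$$
for $x\in\partial E$ and $B_r(x)\subset V$. Moreover, $\Hh^2(V\cap\partial E\setminus\partial^*E)=0$. The set $E^c=V\setminus\overline E$ is also minimal.

(P2) If $\psi_k\to\psi$ and $E_k$ is $\psi_k$-minimal, then a subsequence converges in $L^1_{loc}$ to a $\psi$-minimal set $E$. Compact subsets of $E$ and of $E^c$ eventually lie in $E_k$ and $E_k^c$ respectively.

(P3) Let $\zeta\ge0$ be Lipschitz with compact support in $V$. Then
\begin{equation}\label{eq:sub}
P_\psi(G_1\cup G_2,\zeta)+P_\psi(G_1\cap G_2,\zeta)\le P_\psi(G_1,\zeta)+P_\psi(G_2,\zeta),
\end{equation}
and the same holds with a Borel set in place of $\zeta$. If $E$ is minimal, then replacing $E$ by $G$ in $\{\zeta>t\}$ and integrating in $t$ gives
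\begin{equation}\label{eq:weight}
P_\psi(E,\zeta)\le P_\psi(G,\zeta)+C\int_{E\Delta G}|\nabla\zeta|\,dx .
\end{equation}

(P4) All superlevel sets of a function of $\psi$-least gradient are $\psi$-minimal.

(P5) Half-spaces are minimal. A slab between parallel planes cannot be a component of an entire minimal set, as one sees by removing a large piece of it. If the norm is strictly convex, then a wedge is not minimal: cutting off a long piece of its edge lowers the perimeter.

\subsection{A comparison principle}

The use of all small translations together with an extreme point is taken from Lledos \cite{Lle}, who applied it to Sobolev minimizers.

\begin{lem}\label{lem:comp}
Let $\psi$ be strictly convex and let $E_1,E_2$ be $\psi$-minimal in $V$. If $K=V\cap\overline{E_1}\setminus E_2$ is compact, then it is empty.
\end{lem}

\begin{proof}
Take open sets $K\subset V''\Subset V'\Subset V$. For some $\eps>0$ and all $|h|<\eps$ we have $V'\cap(E_1+h)\setminus E_2\subset V''$. Thus $G_h=E_2\cup(E_1+h)$ and $E_2\cap(E_1+h)$ are competitors in $V'$ for $E_2$ and $E_1+h$ respectively. By \eqref{eq:sub}, $P_\psi(G_h,V')=P_\psi(E_2,V')$.

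Let $\rho$ be a smooth probability density which is positive exactly on $B_\eps$, and let $w=\int\chi_{G_h}\rho(h)\,dh$. Then $\psi(Dw)\le\int\psi(D\chi_{G_h})\rho(h)\,dh$ as measures. On the other hand, the co-area formula and minimality give $\int_{V'}\psi(Dw)\ge P_\psi(E_2,V')$. Hence the two measures coincide. On $V'\cap E_2^c$ this reads
$$\psi(\rho*D\chi_{E_1})=\rho*\psi(D\chi_{E_1}).$$
By continuity the equality holds at each $x\in K$. By \eqref{eq:jensen}, in $B_\eps(x)$ the set $E_1$ is a half-space or the whole ball. Passing to complements, we get the same for $E_2^c$. So near each of its points $K$ is an intersection of at most two closed half-spaces, and it contains a segment centred at that point. This is impossible at a point of $K$ farthest from the origin.
\end{proof}

\subsection{Regular norms}

We call a norm $\psi$ \emph{regular} if $\psi^2$ is smooth away from the origin with positive definite Hessian. Regular norms are dense among all norms. For a regular norm, by \cite{SSA} (see also \cite{DPM}), minimal boundaries in $\R^3$ are smooth, and in any dimension minimal boundaries which converge to a smooth one converge smoothly.

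Let $E$ be $\psi$-minimal in $V$ for an arbitrary norm $\psi$, let $A\Subset V$ be open, and take regular norms $\psi_k\to\psi$. Let $E_k$ minimize $P_{\psi_k}$ among the sets equal to $E$ outside $A$. A subsequence converges to a set $E'$ whose $\psi$-perimeter does not exceed that of $E$. So $E'$ is $\psi$-minimal in $V$. We call it a \emph{replacement of $E$ in $A$}. We do not claim that $E'=E$.

Now let $\psi$ be regular and let $E\subset\R^3$ be $\psi$-minimal. The differential of $z=D\psi(\nu)$ is an endomorphism of the tangent plane of $\partial E$ with real eigenvalues and zero trace. We define the \emph{total curvature measure}
$$\kappa_E(A)=\int_{\partial E\cap A}|\det dz|\,d\Hh^2=\frac12\int_{\partial E\cap A}\tr\big((dz)^2\big)\,d\Hh^2 .$$
It is invariant under dilations. Suppose that $E=\{x_3<u(x')\}$, and put $F(p)=\psi(-p,1)$, $p=\nabla u$ and $q=DF(p)$. Then
\begin{equation}\label{eq:laws}
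\dv q=0,\qquad\dv\big(p_2\,q-F(p)e_2\big)=0 .
\end{equation}
The projection onto $\R^2$ conjugates $dz$ with $-Dq$, so $\det dz=\det Dq\le0$. The components of $q$ are, up to sign, stream functions of the solutions $\partial_iu$ of $\dv(D^2F(p)\nabla\,\cdot\,)=0$. Hence they satisfy the maximum principle. In any dimension, a smooth divergence-free field $z$ satisfies
\begin{equation}\label{eq:div}
\int\zeta\,\tr\big((Dz)^2\big)\,dx=\int D^2\zeta(z,z)\,dx\qquad\text{for all }\zeta\in C_c^\infty .
\end{equation}

The last assertion of the next Lemma is proved by the dilation argument of Clarke \cite{Cla}.

\begin{lem}\label{lem:dir}
Let $\Psi$ be a regular norm on $\R^{d+1}$ and $F(p)=\Psi(-p,1)$. Let $w$ be $L$-Lipschitz on a ball $\overline{B_r}\subset\R^d$. Then $\dv DF(\nabla U)=0$ has a solution $U\in C^\infty(B_r)\cap C(\overline{B_r})$ equal to $w$ on $\partial B_r$, with a modulus of continuity depending only on $L$ and $r$. If $U\ge w$ in $B_r$, then $|\nabla U|\le CL$ in $B_{r/2}$ with an absolute constant $C$.
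\end{lem}

\begin{proof}
Existence is classical. For smooth data it follows from the bounded slope condition \cite{GT}, and for continuous data from the interior gradient estimate \cite{LU,Sim}. For $x_0\in\partial B_r$ and $\delta>0$, the functions $w(x_0)\pm L(\delta+|x-x_0|^2/\delta)$ agree on $\partial B_r$ with affine barriers. This gives a modulus of continuity at the boundary, and comparison with translates of $U$ extends it to the interior.

Let $U\ge w$, and assume that $w(0)=0$. For $y\in B_r$ and $\frac12<\lambda<1$ the function $\lambda^{-1}U(y+\lambda(x-y))$ is a solution. On $\partial B_r$ it is at least $w-CLr(1-\lambda)$, so in $B_r$ it is at least $U-CLr(1-\lambda)$. Letting $\lambda\to1$ we get $(x-y)\cdot\nabla U(x)\le CLr$ for all $x,y\in B_r$.
\end{proof}

\section{Surfaces of bounded total curvature}

\begin{dfn}
An \emph{approximating sequence} in $V$ consists of regular norms $\psi_k\to\phi$ and sets $E_k\to E$, where $E_k$ is $\psi_k$-minimal in any given $V'\Subset V$ for large $k$. We write $\nu_k$ for the normal of $E_k$ and $\kappa_k=\kappa_{E_k}$. The sequence is \emph{tame} if each point of $V$ is the centre of a ball in which the oscillation of $\nu_k$ is at most $\frac1{10}$ for all large $k$. It \emph{converges in $C^1$} if $\partial E\cap V$ is a $C^1$ surface and $\nu_k(x_k)\to\nu(x)$ whenever $\partial E_k\ni x_k\to x\in V$.
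\end{dfn}

For a tame sequence the sets $E_k$ are, near each point of $\partial E$, subgraphs of $1$-Lipschitz functions over a fixed disc. We call such a disc a \emph{chart}. We pass to subsequences without changing notation. The first Lemma is the usual point selection, as in \cite{CS}.

\begin{lem}\label{lem:pick}
If an approximating sequence is not tame, then there are points $y_k\in\partial E_k$ converging in $V$, and radii $r_k\to0$, such that $(E_k-y_k)/r_k$ is a tame approximating sequence in $\R^3$ whose normals oscillate by more than $\frac1{10}$ in $B_4$.
\end{lem}

\begin{proof}
Let $r_k(x)$ be the largest radius of a ball centred at $x$, and contained in a fixed $V'\Subset V$, in which $\nu_k$ oscillates by at most $\frac1{10}$. This function is positive and $1$-Lipschitz. For suitable $V'$ and $\overline{B_\rho(x_0)}\subset V'$ we have $r_k(x_0)\to0$. Let $x_k$ maximize $(\rho-|x-x_0|)/r_k(x)$, and let $r_k=r_k(x_k)$. Then $r_k(\cdot)\ge r_k/2$ on a ball $B_{R_kr_k}(x_k)$ with $R_k\to\infty$. Take $y_k\in\partial E_k\cap B_{2r_k}(x_k)$.
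\end{proof}

\subsection{Vanishing curvature}

A point of a $C^1$ surface is \emph{planar} if the normal is constant near it, and \emph{curved} otherwise. The next Lemma plays the role of the theorem of Hartman and Nirenberg \cite{HN} that surfaces of zero curvature are ruled.

\begin{lem}\label{lem:ruled}
A tame approximating sequence with $\kappa_k\to0$ on compact sets converges in $C^1$. In a chart, each curved point of the limit graph lies on a chord along which the gradient is constant.
\end{lem}

\begin{proof}
Let $u_k\to u$ be the graph functions over a closed disc $\overline B$. Define $F_k,p_k,q_k$ as in Section 2.3, and let $F(p)=\phi(-p,1)$. Write $q^\perp=(-q_2,q_1)$ and choose $v_k$ with $\nabla v_k=q_k^\perp$. We may assume that $v_k\to v$ uniformly. If $p_k(x_k)\to p$ and $q_k(x_k)\to q$, then $q\in\partial F(p)$. As $F$ is strictly convex,
\begin{equation}\label{eq:mono}
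(p-\tilde p)\cdot(q-\tilde q)>0\qquad\text{for }p\ne\tilde p,\quad q\in\partial F(p),\quad\tilde q\in\partial F(\tilde p).
\end{equation}

By a \emph{fibre with slope $p$} we mean a sequence of simple arcs $\gamma_k$, each cutting $B$ into two sides, which converge in the Hausdorff distance to a continuum $\Gamma$ and have the following properties.

(a) For some $q$, we have $p_k\to p$ and $q_k\to q$ uniformly on $\gamma_k$. The functions $u-p\cdot x$ and $v-q^\perp\cdot x$ are constant on $\Gamma$.

(b) $\Gamma$ has measure zero, and $B\setminus\Gamma$ is a union of open sets $D^0,D^1$ whose compact subsets eventually lie on the two respective sides of $\gamma_k$. If both sets are nonempty, then they are separated by a chord contained in $\Gamma$.

Step 1. \emph{Let $x_k\to x$ and $y_k\to y$ in $B$, and let $p_k(x_k)\to p^0$ and $p_k(y_k)\to p^1\ne p^0$. Then there is a fibre separating $x_k$ from $y_k$ whose slope differs from $p^0$ and $p^1$.}

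Rotate so that $p^1-p^0$ is a positive multiple of $e_1$. By \eqref{eq:mono},
$$c^0:=\max\{q_1:q\in\partial F(p^0)\}<\min\{q_1:q\in\partial F(p^1)\}=:c^1 .$$
Let $G_k$ be the inverse of $DF_k$ on $Q_k=DF_k(\overline{B'_1})$. Its derivative is symmetric and positive definite, and $\int_{Q_k}\partial_1G_{k,1}\,dq=\int_{B'_1}\partial_{22}F_k\,dp\le C$. Also $\int_B|\det Dq_k|\to0$. By Sard's theorem, the co-area formula and Fatou's lemma we can choose $c\in(c^0,c^1)$ and a subsequence such that $c$ is a regular value of $q_{k,1}$ and of its restriction to $\partial B$, and
\begin{equation}\label{eq:level}
|\{\partial_2v=c\}|=0,\qquad\int_{\{q_{k,1}=c\}}|dq_{k,2}|\to0,\qquad\int_{\{t:\,(c,t)\in Q_k\}}\partial_1G_{k,1}(c,t)\,dt\le C .
\end{equation}
By the maximum principle $\{q_{k,1}=c\}$ contains no closed curve. A generic path from $x_k$ to $y_k$ crosses this set an odd number of times, so one of its arcs $\gamma_k$ separates $x_k$ from $y_k$.

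By \eqref{eq:level} we may assume that $q_k\to q$ uniformly on $\gamma_k$. By \eqref{eq:mono}, $p_k$ converges uniformly on $\gamma_k$ to the unique $p$ with $q\in\partial F(p)$. Since $q_1=c$, we have $p\ne p^0,p^1$. As $\det Dq_k\le0$, the function $q_{k,2}$ is monotone along $\gamma_k$; let $I_k$ be its range. Then $p_{k,2}$ is monotone as well, so $\int_{\gamma_k}|dp_{k,2}|=\int_{I_k}\partial_2G_{k,2}(c,t)\,dt\to0$. Furthermore,
$$\int_{\gamma_k}|dp_{k,1}|=\int_{I_k}|\partial_2G_{k,1}|\le\Big(\int_{I_k}\partial_1G_{k,1}\Big)^{1/2}\Big(\int_{I_k}\partial_2G_{k,2}\Big)^{1/2}\to0 .$$
Now (a) follows from $d(x\cdot p_k-u_k)=x\cdot dp_k$ and the same identity for $v_k$. In particular $\partial_2v=c$ a.e. on $\Gamma$, so $|\Gamma|=0$. A diagonal argument over the components of $B\setminus\Gamma$ gives $D^0$ and $D^1$.

It remains to find the chord. Put $g=v_k-q^\perp\cdot x-c'$, where $c'$ is the value of $v-q^\perp\cdot x$ on $\Gamma$, and take $\eps_k\to0$ with $|g|+|\nabla g|<\eps_k$ on $\gamma_k$. Let $\ell$ be a line, and let $\omega$ be a component of $B\setminus(\gamma_k\cup\ell)$ with $\partial\omega\subset\gamma_k\cup\ell$. Use orthonormal coordinates $(s,t)$ with $\ell=\{s=0\}$. The function $T=\sgn(g_t)(|g_t|-\eps_k)_+$ vanishes near $\gamma_k$, so integration by parts gives
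$$\int_\omega s^2(g_{ss}T_t-g_{st}T_s)=\int_\omega2s\,T g_{st}=-\int_\omega T^2 .$$
The left side is bounded in absolute value by $C\int_B|\det Dq_k|$. Maximal segments in $\omega$ parallel to $\ell$ end on $\gamma_k$. Hence $\int_\omega|g|\to0$, uniformly in $\omega$. By the first condition in \eqref{eq:level}, such components cannot contain a fixed nonempty open set for infinitely many $k$.

Suppose that $a,b\in D^i$ and that $m\in[a,b]$ lies in $D^{1-i}$. Let $\ell$ be the line through these points. Apply the last remark to six small half-discs centred at $a,m,b$. For large $k$, on either side of $\ell$, each of the three points can be joined to $\partial B$ by a path which avoids $\gamma_k$ and does not return to $\ell$. The path from $m$ is disjoint from the other two, so it ends between them. Thus each of the two arcs of $\partial B\setminus\ell$ contains two ends of $\gamma_k$, which is absurd. Since $D^0\cup D^1$ is dense in $B$, it follows that $\overline{D^0}$ and $\overline{D^1}$ are convex. This proves (b).

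Step 2. \emph{In Step 1 we must have $x\ne y$.}

The continua of two fibres with different slopes have at most one common point. Indeed, by (a) the difference of two common points is orthogonal to $p-\tilde p$ and parallel to $q-\tilde q$, so it is zero by \eqref{eq:mono}. Also, the arcs of such fibres are disjoint for large $k$.

Suppose that $x=y$. We apply Step 1 four times, always to points tending to $x$. We get a fibre $\gamma^1$ separating $x_k$ from $y_k$, then $\gamma^4$ separating $\gamma^1$ from $y_k$, then $\gamma^2$ separating $\gamma^1$ from $\gamma^4$, and finally $\gamma^3$ separating $\gamma^2$ from $\gamma^4$. The slope of each differs from the slopes of the fibres it separates. All four continua join $x$ to $\partial B$.

The sets $B\cap\Gamma^1\setminus\{x\}$ and $B\cap\Gamma^4\setminus\{x\}$ lie on opposite sides of $\Gamma^2$ and accumulate at $x$. So $\Gamma^2$ has a chord, and this chord passes through $x$. The same holds for $\Gamma^3$. One side of $\gamma^2_k$ is disjoint from one side of $\gamma^3_k$, so the two chords cannot cross. Hence they coincide, and $\Gamma^2\cap\Gamma^3$ has more than one point. This is a contradiction.

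Thus $p_k$ is locally equicontinuous, and the convergence is in $C^1$.

Step 3. Let $x$ be curved, and take $y$ close to $x$ with $\nabla u(y)\ne\nabla u(x)$. On the continuum given by Step 1 the gradient is constant and differs from $\nabla u(x)$ and $\nabla u(y)$. So one of the points $x,y$ lies in $D^0$ and the other in $D^1$, and the chord passes between them. It remains to let $y\to x$.
\end{proof}

\begin{prop}\label{prop:zero}
Suppose that an approximating sequence in $\R^3$ is tame in $\R^3\setminus\{o\}$ and that $\kappa_k\to0$ on compact subsets of $\R^3\setminus\{o\}$. Then $\partial E$ is empty or a plane.
\end{prop}

\begin{proof}
By Lemma \ref{lem:ruled}, $\Sigma=\partial E\setminus\{o\}$ is a $C^1$ surface. If all its points are planar, then $\partial E$ is a locally finite union of parallel planes, and (P5) completes the proof. So we have to exclude curved points.

Step 1. \emph{Rulings.} Let $x$ be a curved point in a chart. The gradient takes uncountably many values near $x$, and only countably many at planar points. So there are curved points $x_j\to x$ with $\nabla u(x_j)\ne\nabla u(x)$. Their chords converge to a chord through $x$ which has constant gradient and consists of curved points. No open segment through $x$ in another direction has constant gradient, because it would meet the chords of the points $x_j$.

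It follows that each curved point lies on a unique maximal open segment in $\Sigma$ which consists of curved points and along which $\nu$ is constant. We call it a \emph{ruling}. Different rulings are disjoint, their directions depend continuously on the point, and a ruling cannot end at a point of $\Sigma$. Thus each ruling is a line or a ray issuing from $o$.

Step 2. \emph{If a ruling is a line, then $\Sigma$ contains the graph of a non-affine function $h(x_2)$ over a strip $\R\times(\xi_1,\xi_2)$.}

Let this ruling be the $x_1$-axis, with normal $e_3$. Let $N$ be the closed set of small $\xi$ for which the point over $(0,\xi)$ is curved. For $\xi\in N$ the ruling $R_\xi$ through this point is a line, by continuity. It projects onto $\{x_2=\xi+\theta(\xi)x_1\}$. Since chords do not cross, $\theta$ is Lipschitz.

Fix $\xi\in N$ and $T>0$. In a neighbourhood of $R_\xi\cap\{|x_1|\le T\}$ the surface is a graph. So for $\xi'\in N$ close to $\xi$ the two projections do not meet in $\{|x_1|\le T\}$, which means that $|\theta(\xi')-\theta(\xi)|\le|\xi'-\xi|/T$. At the two ends of a gap of $N$ the rulings are disjoint lines in one plane, so they are parallel. If we extend $\theta$ as a constant over each gap, we get a Lipschitz function whose derivative vanishes a.e. Hence $\theta=0$.

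Every curved point near the origin lies on some $R_\xi$. Thus $\nabla u$ is independent of $x_1$ there, so $u=h(x_2)$ with $h$ not affine. Choose $\xi_1<\xi_2$ in $N$ with $h'(\xi_1)\ne h'(\xi_2)$. For $\xi\in N$ the line $\{(x_1,\xi,h(\xi)):x_1\in\R\}$ lies in $\Sigma$. For $\xi\in(\xi_1,\xi_2)\setminus N$, follow this line from $x_1=0$. It stays in $\Sigma$ until it meets a first curved point. The ruling through such a point lies in the plane of the two rulings which bound the gap, and it meets neither of them. So it is the line we are following, although this line contains planar points. Hence no curved point is met, and the claim follows.

Step 3. \emph{If there are rulings and all are rays, then $\Sigma$ contains the graph of a non-linear $1$-homogeneous function over a sector $\{|x_2|<\eps x_1\}$.}

Take $o$ as the origin. The continuous function $x\cdot\nu$ vanishes at curved points and takes countably many values at planar points. So it vanishes on each component of $\Sigma$ which has a curved point. Such a component is a cone.

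Step 4. \emph{Neither graph can occur.} Over compact parts of the strip or the sector, $\partial E_k$ contains graphs converging in $C^1$. Put $p=\nabla u$. A weak$^*$ limit $q$ of $q_k$ is bounded and satisfies \eqref{eq:laws} and $q\in\partial F(p)$ a.e. These are convex conditions on $q$, and $p$ is invariant under translations in $x_1$, respectively under dilations. Averaging over long intervals in this group and taking a weak$^*$ limit, we may assume that $q$ is invariant too. On the strip, $\dv q=0$ then shows that $q_2$ is constant. By \eqref{eq:mono}, $h'$ is constant, a contradiction.

On the sector, $p$ and $q$ are functions of $\theta=x_2/x_1$. For a bounded field $X(\theta)$, the equation $\dv X=0$ means that $X_2-\theta X_1$ is Lipschitz with derivative $-X_1$. In particular $q_2-\theta q_1$ is continuous. Write $a=p_2$ and $b=q_1$. For every $s$ and a.e. $t$ consider the field
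$$X=(a-a(s))(q-q(t))-\big[F(p)-F(p(s))-q(t)\cdot(p-p(s))\big]e_2 .$$
It is divergence-free by \eqref{eq:laws} and because $p$ is a gradient. Evaluating $X_2-\theta X_1$ at $s$ and at $t$, we obtain
\begin{equation}\label{eq:breg}
D(s,t):=F(p(s))-F(p(t))-q(t)\cdot(p(s)-p(t))=\int_t^s(a-a(s))(b-b(t))\,d\theta .
\end{equation}
By strict convexity $D\ge0$, and $D(s,t_j)\to0$ implies $p(t_j)\to p(s)$.

As $u$ is homogeneous and not linear, $a$ is not constant. Choose $s_0<s_1$ such that $a(s_0)\ne a(s_1)$ and $a$ lies between these two values on $[s_0,s_1]$. For a.e. $t\in(s_0,s_1)$, \eqref{eq:breg} gives
$$D(s_0,t)=\int_{s_0}^t(a-a(s_0))(b(t)-b)\,d\theta,\qquad D(s_1,t)=\int_t^{s_1}(a(s_1)-a)(b(t)-b)\,d\theta .$$
If $a(s_0)<a(s_1)$, take $t_j$ such that $b(t_j)$ tends to the essential infimum of $b$ on $(s_0,s_1)$. Otherwise use the essential supremum. In both cases the two integrals have upper limit at most zero. So $p(t_j)$ tends both to $p(s_0)$ and to $p(s_1)$, a contradiction.
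\end{proof}

\subsection{Bounded curvature}

\begin{thm}\label{thm:compact}
An approximating sequence for which $\kappa_k$ is bounded on compact sets converges in $C^1$.
\end{thm}

\begin{proof}
Firstly, a sequence with $\kappa_k\to0$ on compact sets is tame. Otherwise, the rescaled sequence from Lemma \ref{lem:pick} would converge in $C^1$ to a half-space, by Lemma \ref{lem:ruled} and Proposition \ref{prop:zero}. This contradicts the oscillation of its normals.

In the general case we may assume that $\kappa_k$ converges weakly to a Radon measure $\kappa$. Fix a point, say the origin, and a small $\delta>0$. We claim that for some $r>0$ and all large $k$ the oscillation of $\nu_k$ in $\overline{B_{2r}}\setminus B_{r/2}$ is less than $\delta$. If not, then for $r_j=1/j$ we find $k_j\to\infty$ for which this fails and
$$\kappa_{k_j}\big(\overline{B_{\sqrt{r_j}}}\setminus B_{r_j^2}\big)\le\kappa\big(\overline{B_{\sqrt{r_j}}}\setminus\{0\}\big)+1/j\to0 .$$
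The curvature of $E_{k_j}/r_j$ tends to zero on compact subsets of $\R^3\setminus\{0\}$. So this sequence is tame there, and it converges there in $C^1$ to a set whose boundary is empty or a plane. This proves the claim.

Let $e$ be a vector with $\nu_k\cdot e>0$ in the annulus. For small $t>0$ the set $(\overline{E_k}-te)\setminus E_k$ does not meet $B_{3r/2}\setminus B_r$. By Lemma \ref{lem:comp} it does not meet $B_r$, so $\nu_k\cdot e\ge0$ in $B_r$. Thus the normals in $B_r$ lie in the convex cone generated by the normals in the annulus, and they oscillate by at most $C\delta$. The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

\begin{cor}\label{cor:graph}
{\rm(i)} An approximating sequence converges in $C^1$ if it is tame, or if $\nu_k\cdot e\ge a$ for a fixed unit vector $e$ and a fixed $a>0$.

{\rm(ii)} For $a,\delta>0$ there are $r>0$ and a neighbourhood of $\phi$ with the following property. If $\psi$ is a regular norm in this neighbourhood, $E$ is $\psi$-minimal in $B_1$ and $\nu\cdot e\ge a$ for some unit vector $e$, then $\nu$ oscillates by at most $\delta$ in $B_r$.
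\end{cor}

\begin{proof}
In (i) the surfaces are locally uniformly Lipschitz graphs. As in \cite{DSS}, identity \eqref{eq:div} for the bounded fields $q_k$ bounds $\tr((Dq_k)^2)=2|\det Dq_k|$ in $L^1_{loc}$. So Theorem \ref{thm:compact} applies. Part (ii) follows from (i) by contradiction and (P2).
\end{proof}

\section{Strictly convex unit ball $B_\phi(0,1)$}

We now pass to arbitrary minimal sets, for which no curvature bound is available. We denote by $\Sing E$ the relatively closed set of points of $\partial E$ near which $\partial E$ is not a $C^1$ surface. We say that $E$ is \emph{$\eps$-flat} in $B_r(x)$ in the direction $e$, where $|e|=1$, if in this ball
$$\{y:(y-x)\cdot e<-\eps r\}\subset E\subset\{y:(y-x)\cdot e<\eps r\}.$$

\subsection{Regularity at flat points}

We begin with a Liouville theorem.

\begin{lem}\label{lem:slab}
If $E$ is $\phi$-minimal in $\R^3$ and $\{x_3<-1\}\subset E\subset\{x_3<1\}$, then $E$ is a half-space.
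\end{lem}

\begin{proof}
It is enough to show that $K=(\overline E-h)\setminus E$ is empty for each $h$ with $h_3>0$. Suppose it is not. By Lemma \ref{lem:comp}, $K$ meets the cylinder $\{|x'|=r\}$ for all large $r$.

Let $\mu$ and $\sigma$ be the projections onto $\R^2$ of the measures $\phi(\nu)\Hh^2$ and $\nu\Hh^2$ on $\partial E$. By (P1) they are uniformly bounded on unit discs. We have $\sigma=(-Dw,\mathcal L^2)$, where $w=-1+\int_{-1}^1\chi_E\,dx_3$. Let $\rho$ be the standard Gaussian on $\R^2$, and put
$$G=\{x_3<\rho*w\},\qquad g=\rho*\mu-\phi(\rho*\sigma)\ge0 .$$
Suppose that $g(x_j')\to0$. By lower semicontinuity and \eqref{eq:jensen}, every limit of $E-(x_j',0)$ has constant normal, so it is a horizontal half-space. The translates of $G$ then converge to the same half-space. Hence for each $\eps>0$ there is $\delta>0$ such that, for the cylinder $Z=B_1'(x')\times\R$,
\begin{equation}\label{eq:good}
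g(x')<\delta\quad\Longrightarrow\quad K\cap Z=\emptyset\ \text{ and }\ |(E\Delta G)\cap Z|<\eps .
\end{equation}
In particular, $\int_{B_R'}g\ge cR$ for large $R$.

Let $\zeta(x')$ be a standard cut-off between $B_R'$ and $B'_{2R}$. Since $\rho$ is even and $|D^2\zeta|\le CR^{-2}$, we have $\int(\rho*\zeta-\zeta)\,d\mu\le C$. By \eqref{eq:weight}, with an additional vertical cut-off outside the slab,
$$\int\zeta g=\int(\rho*\zeta-\zeta)\,d\mu+P_\phi(E,\zeta)-P_\phi(G,\zeta)\le C+\frac CR\,|(E\Delta G)\cap\{|x'|<2R\}| .$$
This gives $\int_{B'_R}g\le CR$. By Chebyshev's inequality and \eqref{eq:good}, the volume on the right is then $o(R^2)$. So in fact $\int_{B_R'}g=o(R)$, a contradiction.
\end{proof}

Let $\xi^e$ be the component of $\xi$ orthogonal to a unit vector $e$. We measure how far $E$ is from being a Lipschitz subgraph in a ball $B$ by
$$m(E,B)=\min_{|e|=1}\ \sup\big\{(x-y)\cdot e-|(x-y)^e|:\ x\in\overline E\cap B,\ y\in B\setminus E\big\}.$$
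If $E$ is $\eps$-flat in $B_r$, then $m(E,B_r)\le2\eps r$. We show that smallness of $m$ passes to smaller scales. As in \cite{Fig}, the surface is compared with a solution of the non-parametric problem.

\begin{lem}\label{lem:decay}
There are $\theta,\eta_0\in(0,1)$ and a neighbourhood of $\phi$ with the following property. Let $\psi$ be a regular norm in this neighbourhood, let $E$ be $\psi$-minimal in $B_1$ with $0\in\partial E$, and let $0<\eta\le\eta_0$. If $m(E,B_1)\le\eta$, then $m(E,B_\theta)\le\theta\eta$.
\end{lem}

\begin{proof}
Step 1. Let $e_3$ be the optimal direction in $B_1$. For $i=1,2$ define the $i$-Lipschitz functions
$$w_i(x')=\sup\{y_3-i|x'-y'|:y\in\overline E\cap B_1\}.$$
Then $|w_1(x')|\le|x'|+\eta$, and in $B_1$ we have $\{x_3<w_1-\eta\}\subset E\subset\{x_3<w_2\}$. So $w_1-\eta\le w_2\le w_1$ on $\overline{B'_{1/4}}$. On this disc, only points with $|x'-y'|\le2\eta$ matter in the definition of $w_2$. Thus in $V=B'_{1/4}\times(-\frac12,\frac12)$ the function $w_2$ is the upper envelope of the minimal sets $E-(h',2|h'|)$ with $|h'|\le2\eta$.

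Let $u$ be the solution from Lemma \ref{lem:dir} on $B'_{1/4}$ with boundary values $w_2$. Apply Lemma \ref{lem:comp} in $V$ to these translates and the subgraphs of $u+s$, $s>0$. We get $u\ge w_2$, so $|\nabla u|\le C$ on $B'_{1/8}$. Applying the same Lemma to the subgraphs of $u-\eta-s$ and to $E$, we conclude that
\begin{equation}\label{eq:trap}
\{x_3<u-\eta\}\subset E\subset\{x_3<u\}\qquad\text{in }V .
\end{equation}
By Corollary \ref{cor:graph}(ii) we can fix $\theta$ so that $\nabla u$ oscillates by at most $\frac1{100}$ in $B'_{2\theta}$, provided that $\psi$ is close to $\phi$ and $\eta$ is small.

Step 2. Suppose that with this $\theta$ the conclusion fails for $\psi_k\to\phi$, $\eta_k\to0$ and sets $E_k$. After rotations, which replace $\phi$ by a rotated norm, we may use Step 1 to get functions $u_k$. Let $e_k\to e$ be the upward normals to their graphs over the origin. There are points $x_k\in\overline{E_k}$ and $y_k\notin E_k$ in $B_\theta$ such that $\xi_k=x_k-y_k$ satisfies
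$$\xi_k\cdot e_k>|\xi_k^{e_k}|+\theta\eta_k .$$
In particular $\xi_k\cdot e_k\ge|\xi_k|/\sqrt2$. On the other hand, \eqref{eq:trap} gives $\xi_k\cdot e_k\le\frac1{100}|\xi_k|+\eta_k$. Hence $\theta\eta_k\le|\xi_k|\le2\eta_k$, and $x_k$ is within $C\eta_k$ of the graph of $u_k$.

By Corollary \ref{cor:graph}(i), $u_k$ converges in $C^1$. So by \eqref{eq:trap} the sets $(E_k-x_k)/\eta_k$ converge to a $\phi$-minimal set lying between two half-spaces with a common normal $n$, where $|n-e|\le\frac1{100}$. By Lemma \ref{lem:slab} the limit is a half-space. Therefore $\xi=\lim\xi_k/\eta_k$ satisfies $\xi\cdot n\le0$. This contradicts $\xi\ne0$ and $\xi\cdot e\ge|\xi|/\sqrt2$.
\end{proof}

\begin{thm}\label{thm:flat}
For each $\delta>0$ there are $\eps>0$ and a neighbourhood of $\phi$ with the following property. Let $\psi$ be a strictly convex norm in this neighbourhood. If $E$ is $\psi$-minimal and $\eps$-flat in $B_1$ in the direction $e$, then $\partial E\cap B_{1/4}$ is a $C^1$ surface on which $|\nu-e|\le\delta$.
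\end{thm}

\begin{proof}
We may assume that $\delta$ is small.

Step 1. We first prove the statement for regular norms, with $B_{1/2}$ in place of $B_{1/4}$. If it fails, there is an approximating sequence in $B_1$ which converges to a half-space, but not in $C^1$. By Corollary \ref{cor:graph}(i) it is not tame. Let $\widetilde E_k=(E_k-y_k)/r_k$ be given by Lemma \ref{lem:pick}. This sequence is tame, so it converges in $C^1$ to a set $\widetilde E$.

For a fixed small $\rho$ we have $m(E_k,B_\rho(y_k))\to0$. Iterating Lemma \ref{lem:decay}, we get
$$\sup_{r\le\rho}\ r^{-1}m(E_k,B_r(y_k))\to0 .$$
Hence $m(\widetilde E,B_R)=0$ for every $R$. So in $B_R$ the normal of $\widetilde E$ satisfies $\nu\cdot e_R\ge1/\sqrt2$ for some unit vector $e_R$, and for large $k$ the normal of $\widetilde E_k$ satisfies $\nu_k\cdot e_R\ge\frac12$ in $B_{R/2}$. If $R$ is large, Corollary \ref{cor:graph}(ii) shows that it oscillates by less than $\frac1{10}$ in $B_4$. This is a contradiction.

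Step 2. Now let $\psi$ be strictly convex and $e=e_3$. The sets $E_k$ which define a replacement of $E$ may be taken $\eps$-flat in $B_1$, because by \eqref{eq:sub} truncation by the two half-spaces does not increase the perimeter.

Let $E'$ be such a replacement of $E$ in $\{\frac14<|x'|<\frac34,\ |x_3|<\frac12\}$. Take $\eps$ small, and apply Step 1 to the sets $E_k$ in the balls of radius $\frac14$ centred on the circle $\{|x'|=\frac12,\ x_3=0\}$. It follows that $E'$ is a Lipschitz subgraph over the annulus $\{\frac7{16}<|x'|<\frac9{16}\}$.

Let $E''$ be a flat replacement of $E'$ in $\{|x'|<\frac12,\ |x_3|<\frac12\}$. By Step 1, and by Corollary \ref{cor:graph}(i) with $\psi$ in place of $\phi$, the conclusion of the Theorem holds for $E''$. Over $\{\frac12<|x'|<\frac9{16}\}$ the sets $E'$ and $E''$ are the same subgraph. So for small $t>0$ Lemma \ref{lem:comp} gives $E'-te_3\subset E''$ and $E''-te_3\subset E'$ over $B'_{9/16}$. Hence $E'=E''$. Finally, $E=E'$ in $B_{1/4}$.
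\end{proof}

\begin{cor}\label{cor:usc}
If $E$ is $\phi$-minimal, then $\Hh^2(\Sing E)=0$. If the norms $\psi_k\to\phi$ are strictly convex, the sets $E_k\to E$ are $\psi_k$-minimal, and $\Sing E_k\ni x_k\to x$, then $x\in\Sing E$.
\end{cor}

\begin{proof}
In small balls around a point of $\partial^*E$, or around a point of $\partial E\setminus\Sing E$, the set $E$ is as flat as we wish. Now use (P1), (P2) and Theorem \ref{thm:flat}.
\end{proof}

\subsection{Size of the singular set}

We have neither a monotonicity formula nor a second variation. Instead, we consider the \emph{sweeps}
$$E^h=\bigcup_{0\le s\le1}(E+sh).$$
We will see that each singular point makes some sweep of length $\tau$ lose minimality by $c\tau^2$, whereas the total loss is $o(\tau)$. By Corollary \ref{cor:usc} and the area formula, almost every line in a given direction meets $\partial E$ in a locally finite set of regular points, and does so transversally. We call such lines \emph{generic}.

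\begin{lem}\label{lem:total}
Let $E$ be $\phi$-minimal in $B_2$, let $|e|=1$ and let $\tau_j\downarrow0$. Suppose that $G_j$ equals $E^{\tau_je}$ outside $B_{1/2}$ and that $|G_j\Delta E^{\tau_je}|\le C\tau_j^2$. Then
$$P_\phi(G_j,B_{2/3})\ge P_\phi(E^{\tau_je},B_{2/3})-o(\tau_j).$$
\end{lem}

\begin{proof}
Write $P=P_\phi$, $A_t=E^{te}$ and $E_s=E+se$. Volumes are taken in $B_{3/2}$, and weights are supported there. Integrating over generic lines, we get $|A_t\setminus E|\le Ct$. Put
$$T_t(\xi)=t^{-1}\big(P(A_t,\xi)-P(E,\xi)\big).$$
For $\xi\ge0$, \eqref{eq:weight} gives $T_t(\xi)\ge-C\|\nabla\xi\|_\infty$. For any set $U$, \eqref{eq:sub} and \eqref{eq:weight} give
$$P(U\cup E_s,\xi)-P(U,\xi)\le P(E_s,\xi)-P(U\cap E_s,\xi)\le C\|\nabla\xi\|_\infty|E_s\setminus U| .$$
We build $A_t$ from $E$ by adding translates one at a time and use lower semicontinuity. This shows that sweeps have locally finite perimeter and that $T_t(\xi)\le C\|\nabla\xi\|_\infty$. By linearity, $|T_t(\xi)|\le C\|\nabla\xi\|_\infty$ for $\xi$ of any sign.

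Let $0\le s\le t$ and $0<\tau\le t$. The set $A_s\cap(A_\tau+se)$ contains $E_s$. If $x$ lies in the difference of these sets, then $x-se$ belongs to a gap of $E$ of length at most $2t$ on a line parallel to $e$, and it is within $\tau$ of an end of this gap. Therefore
\begin{equation}\label{eq:overlap}
\big|\big(A_s\cap(A_\tau+se)\big)\setminus E_s\big|\le\tau\,\omega(t),
\end{equation}
where $\omega(t)$ is the integral, over the lines, of the number of such gaps. By dominated convergence, $\omega(t)\to0$ as $t\to0$.

Fix a nonnegative $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Suppose that along a subsequence $G_j$ lowers the perimeter by at least $\delta\tau_j$, where $\delta>0$. Fix a small $t$. For $\tau=\tau_j<t$ let $n=\lfloor t/\tau\rfloor$, and define
$$G^i=G_j+i\tau e,\qquad U_0=E,\qquad U_{i+1}=U_i\cup G^i\qquad(0\le i<n).$$
Then $|U_i\Delta A_{i\tau}|\le Ci\tau^2\le Ct\tau$. By \eqref{eq:overlap}, $|(U_i\cap G^i)\Delta E_{i\tau}|\le\tau(\omega(t)+Ct)$. Using \eqref{eq:sub}, \eqref{eq:weight} and the bound on $T_\tau$, we obtain
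\begin{align*}
P(U_{i+1},\zeta)-P(U_i,\zeta)&\le P(G^i,\zeta)-P(E_{i\tau},\zeta)+C\tau(\omega(t)+t)\\
&\le\tau\big(T_\tau(\zeta(\cdot+i\tau e))-\delta\big)+C\tau(\omega(t)+t)\\
&\le\tau\big(T_\tau(\zeta)-\delta+C(\omega(t)+t)\big).
\end{align*}
Sum over $i$ and let $j\to\infty$. Since $U_n\to A_t$, lower semicontinuity gives
$$T_t(\zeta)\le\liminf_jT_{\tau_j}(\zeta)-\delta+C(\omega(t)+t).$$
Now take $t=\tau_l$ and let $l\to\infty$. As the numbers $T_{\tau_l}(\zeta)$ are bounded, we reach a contradiction.
\end{proof}

\begin{lem}\label{lem:local}
There are $R,c>0$ and a finite set $H\subset B_R\setminus\{0\}$ with the following property. If $E$ is $\phi$-minimal in $B_{3R}$ and $0\in\Sing E$, then for some $h\in H$ the perimeter of $E^h$ or of $(E^c)^h$ can be lowered by $c$ through a modification compactly contained in $B_R$.
\end{lem}

\begin{proof}
Suppose not. Let $R\to\infty$ and $c\to0$, and let $H$ increase to a countable dense set. The counterexamples $E_k$ converge to an entire minimal set $E$, and $0\in\Sing E$ by Corollary \ref{cor:usc}. Looking at generic lines, we see that $E^h$ and $(\overline E)^h$ differ by a null set and depend continuously on $h$ in $L^1_{loc}$. By (P2), $E_k^h\to E^h$. The proof of (P2) also applies to sets which are minimal up to an error tending to zero. Thus $E^h$, and likewise $(E^c)^h$, is minimal for every $h$.

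Suppose that a generic line meets $\partial E$ at two consecutive points $x,y$. Passing to $E^c$ if necessary, we may assume that the open segment between them lies in $E^c$. Then $\nu(x)\cdot(y-x)>0>\nu(y)\cdot(y-x)$. Let $h=(1-s)(y-x)$ with $s$ small. By transversality, near $y$ the set $E^h$ equals $E\cup(E+h)$. So as $s\downarrow0$ the complements of $(E^h-y)/s$ converge to
$$\{w:w\cdot\nu(y)>0\}\cap\{w:(w+y-x)\cdot\nu(x)>0\}.$$
This set contains $(x-y)/2$, so it is a wedge or a slab. It is also minimal, which contradicts (P5).

Hence generic lines meet $\partial E$ at most once. It follows that $\overline E$ and $\overline{E^c}$ are convex. So $E$ is a half-space, although $0\in\Sing E$.
\end{proof}

\begin{thm}\label{thm:size}
There is $\alpha=\alpha(\phi)<1$ such that $\Hh^\alpha(\Sing E)=0$ for every $\phi$-minimal set $E$. In particular, this holds for every superlevel set of every solution of \eqref{problem}.
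\end{thm}

\begin{proof}
We first show that $\Hh^1(\Sing E)=0$. Otherwise, after rescaling, $E$ is minimal in $B_2$ and $\Sing E\cap B_{1/4}$ has positive one-dimensional Hausdorff content. Then for some $c'>0$ and all small $\tau$ there are $\lceil c'/\tau\rceil$ disjoint balls of radius $R\tau$ centred in this set. Apply Lemma \ref{lem:local} in each of them. Along a sequence $\tau\to0$, the same $h\in H$ and the same one of the sets $E$, $E^c$ occur in a fixed fraction of the balls. Modifying the sweep by $\tau h$ in these balls changes the set by a volume at most $C\tau^2$ and lowers the perimeter by $c\tau$. This contradicts Lemma \ref{lem:total}.

The exponent improves by compactness, as in Almgren's part of \cite{SSA}. If $E$ is minimal in $B_2$, cover $\Sing E\cap\overline{B_1}$ by finitely many open balls, centred in $\overline{B_1}$, with $\sum r_i<\frac14$. By Corollary \ref{cor:usc} the same balls work for all minimal sets close to $E$. By (P2), finitely many such families serve for all $E$. Choose $\alpha<1$ so that $\sum r_i^\alpha\le\frac12$ for each family. Repeating the covering inside each ball, we get $\Hh^\alpha(\Sing E\cap\overline{B_1})=0$.
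\end{proof}

\subsection{Absence of singularities}

Identity \eqref{eq:div} in $\R^3$ bounds the total curvature on average over the level surfaces, with no ellipticity constant. To justify this we use stretched graphs in $\R^4$, as in Ilmanen's elliptic regularization \cite{Ilm}.

\begin{thm}\label{thm:ae}
Let $u$ be a locally Lipschitz function of $\phi$-least gradient in $\Omega\subset\R^3$. Then for almost every $t$ the set $\{u=t\}$ is empty or a $C^1$ surface.
\end{thm}

\begin{proof}
The statement is local. Let $u$ be $1$-Lipschitz on $\overline{B_2}\subset\Omega$; we prove the claim in $B_{1/4}$.

Step 1. Take regular norms $\Psi_k$ on $\R^4$ converging to $\phi(\xi)+|s|$. The norms $\psi_k=\Psi_k(\cdot,0)$ are regular and converge to $\phi$. For $\eps>0$ consider the equation
\begin{equation}\label{eq:reg}
\dv z=0,\qquad z=D_\xi\Psi_k(-\nabla U,\eps),
\end{equation}
which is of the type treated in Lemma \ref{lem:dir}. Let $W=W_{k,\eps}$ be its solution in $B_2$ with boundary values $u$. These functions are equicontinuous. The integrands differ from $\phi(\xi)$ by $o(1)(1+|\xi|)$ as $k\to\infty$ and $\eps\to0$, so every limit is of $\phi$-least gradient; compare \cite[Section 3]{Gor}. Lemma \ref{lem:comp}, applied to superlevel sets of the limit and of $u$ at different heights, shows that the limit is $u$. Thus $W\to u$ uniformly.

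On $\overline{B_1}$ let $w(x)=\max_{|h|\le1}(W(x+h)-2|h|)$. The maximum is attained for $|h|\le2\|W-u\|_\infty$. So for large $k$ and small $\eps$ the function $w$ is $2$-Lipschitz, and $w\to u$. Let $U=U_{k,\eps}$ solve \eqref{eq:reg} in $B_1$ with boundary values $w$. Comparison with each function $W(\cdot+h)-2|h|$ gives $U\ge w$. By Lemma \ref{lem:dir}, $|\nabla U|\le C$ in $B_{1/2}$. As before, $U\to u$ uniformly.

The fields $z$ are uniformly bounded. Moreover $\tr((Dz)^2)\ge0$, because $Dz$ is the product of a positive definite matrix and a symmetric one. By the co-area formula and \eqref{eq:div},
\begin{equation}\label{eq:avg}
\int_\R\int_{\{U=t\}\cap B_{1/4}}\tr\big((Dz)^2\big)\,d\Hh^2\,dt\le C\int_{B_{1/4}}\tr\big((Dz)^2\big)\,dx\le C,
\end{equation}
where $C$ does not depend on $k$ or $\eps$.

Step 2. Fix a large $k$, and let $U_{k,\eps}\to U_k$ uniformly along a sequence $\eps\to0$. The subgraphs of $(U_{k,\eps}-t)/\eps$ are $\Psi_k$-minimal in $B_1\times\R$. For a.e. $t$ they converge to $E_{k,t}\times\R$, where $E_{k,t}=\{U_k>t\}$. Comparison in long cylinders shows that $E_{k,t}$ is $\psi_k$-minimal. Hence its boundary is smooth, and the graphs converge smoothly.

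The matrix $Dz$ is conjugate to the differential of $D\Psi_k(N)$ along the graph, where $N$ is the normal of the graph. On the limit cylinder, the eigenvalues of this differential are zero and those of $d(D\psi_k(\nu))$ on $\partial E_{k,t}$. So Fatou's lemma and \eqref{eq:avg} give
$$\int_\R\kappa_{E_{k,t}}(B_{1/4})\,dt\le C .$$

Step 3. Let $k\to\infty$. For a.e. $t$ we have $E_{k,t}\to\{u>t\}$ and, by Fatou's lemma, $\liminf_k\kappa_{E_{k,t}}(B_{1/4})<\infty$. By Theorem \ref{thm:compact}, the boundary of $\{u>t\}$ is $C^1$ in $B_{1/4}$. This boundary equals $\{u=t\}$ unless $t$ is a local extreme value of $u$, and there are only countably many such values.
\end{proof}

If $\Omega$ is smooth and uniformly convex and $f\in C^2(\partial\Omega)$, then the bounded slope condition holds. The solutions of \eqref{eq:reg} with boundary values $f$ are then uniformly Lipschitz, and a subsequence converges to a Lipschitz solution of \eqref{problem}. Theorem \ref{thm:ae} applies to this solution.

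Let $\mathcal R$ be the set of strictly convex norms on $\R^3$ for which no minimal set has a singular point.

\begin{thm}\label{thm:open}
A strictly convex norm belongs to $\mathcal R$ if and only if all its entire minimal sets are half-spaces. The set $\mathcal R$ is open and dense among strictly convex norms. It contains every strictly convex norm which is of class $C^{1,1}$ away from the origin.
\end{thm}

\begin{proof}
By Corollary \ref{cor:usc}, a blow-up at a singular point is a singular entire minimal set. Conversely, let $\phi\in\mathcal R$, and let $E$ be entire with $0\in\partial E$. For some $R_k\to\infty$ the sets $E/R_k$ converge. The limit is $C^1$ at the origin, with normal $e$. For each $\delta$, Theorem \ref{thm:flat} gives $r>0$ such that $|\nu-e|\le\delta$ on $\partial E\cap B_{rR_k}$ for large $k$. So $E$ is a half-space.

Openness follows from (P2) and Corollary \ref{cor:usc}. Density holds because regular norms belong to $\mathcal R$.

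Finally, let $\phi$ be of class $C^{1,1}$ and let $E$ be entire. We use logarithmic translations, as in \cite{SV}. Let $\zeta=\min\{1,2(\log(R/|x|))_+/\log R\}$, and let $\Phi_h(x)=x+\zeta(x)h$ for $|h|\le1$. The cofactor matrix of $D\Phi_h$ sends $\nu$ to $\nu+(h\cdot\nabla\zeta)\nu-(h\cdot\nu)\nabla\zeta$. By (P1), for large $R$,
$$P_\phi(\Phi_hE,B_{2R})+P_\phi(\Phi_{-h}E,B_{2R})-2P_\phi(E,B_{2R})\le C\int_{\partial E}|\nabla\zeta|^2d\Hh^2\le\frac C{\log R}.$$
Let $\rho$ be a smooth even probability density which is positive exactly on $B_1$, and let $w=\int\chi_{\Phi_hE}\,\rho(h)\,dh$. By minimality, $\int_{B_{2R}}\phi(Dw)\ge P_\phi(E,B_{2R})$. So the nonnegative measure $\int\phi(D\chi_{\Phi_hE})\rho(h)\,dh-\phi(Dw)$ has mass at most $C/\log R$. In $B_{\sqrt R-1}$ its density is $\rho*\phi(D\chi_E)-\phi(\rho*D\chi_E)$. Letting $R\to\infty$ and using \eqref{eq:jensen}, we see that $\nu$ is locally constant. By (P5), $E$ is a half-space.
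\end{proof}

For example, the norm $l_p$ belongs to $\mathcal R$ for all $p\in(p_0,\infty)$, with some $p_0<2$. Theorems \ref{thm:size} and \ref{thm:ae} cover all $p\in(1,\infty)$.

\section{Non-strictly convex unit ball $B_\phi(0,1)$}

The hypothesis of Section 4 cannot be weakened.

\begin{prop}
If $B_\phi(0,1)$ is not strictly convex, then there is a Lipschitz function of $\phi$-least gradient in $\R^3$ each of whose level surfaces is singular along a line.
\end{prop}

\begin{proof}
Let $[a,b]\subset\partial B_\phi(0,1)$ with $a\ne b$. There is a vector $z$ such that $z\cdot\xi\le\phi(\xi)$ for all $\xi$, with equality at $a$ and $b$. Put $u(x)=\max\{a\cdot x,b\cdot x\}$. If $v-u$ has compact support in a ball $B$, then
$$\int_B\phi(Du)=\int_Bz\cdot Du=\int_Bz\cdot Dv\le\int_B\phi(Dv).$$
Since $a$ and $b$ are not parallel, each level surface bounds a wedge.
\end{proof}

Nevertheless, some regularity survives for one of the minimizers if the norm is close to $\mathcal R$. This includes all sufficiently fine crystalline approximations of a regular norm.

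\begin{prop}
Each $\phi_0\in\mathcal R$ has a neighbourhood, in the space of all norms, with the following property. If $\phi$ lies in it, $E$ is $\phi$-minimal in $V$ and $A\Subset V$ is open, then there is a $\phi$-minimal set equal to $E$ outside $A$ whose boundary in $A$ is a Lipschitz surface.
\end{prop}

\begin{proof}
There is $r>0$ such that, for regular norms close to $\phi_0$, the normal of any set minimal in $B_1$ oscillates by at most $\frac1{10}$ in $B_r$. Otherwise, by Theorem \ref{thm:flat}, a limit of counterexamples would be a $\phi_0$-minimal set singular at the origin. Hence the sets which define a replacement of $E$ in $A$ are locally uniformly Lipschitz subgraphs in $A$, and so is their limit.
\end{proof}

\section{Conclusion}

In three dimensions, as in two, it is strict convexity of $B_\phi(0,1)$ that governs the regularity of level surfaces. By Sections 4 and 5, the following conditions on a norm on $\R^3$ are equivalent: the unit ball is strictly convex; the singular set of every minimal set has dimension less than one; almost every level surface of every locally Lipschitz least gradient function is $C^1$.

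The dimension enters through Section 3, which uses planar topology. Theorem \ref{thm:open} does not extend to $\R^4$, where Morgan \cite{Mor} found a singular minimizing cone for a smooth elliptic norm.

One question remains open: whether $\mathcal R$ contains all strictly convex norms on $\R^3$. By Theorem \ref{thm:open}, this is equivalent to the Bernstein property for all such norms. By Theorem \ref{thm:compact}, at a singular point the total curvature of every approximating sequence would have to be unbounded.

\end{document}
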